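\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tho}{\text{\th}}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bu}{\mathbf u}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{On closed algebraically special Einstein spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the closed Lorentzian Einstein $4$-manifolds whose Weyl tensor is algebraically special at every point. Apart from plane waves, exactly two geometries occur. One is a vacuum pp-wave with exponential profile, whose closed quotients are geodesically incomplete. The other is a complete Lorentzian counterpart of the Page metric, with positive cosmological constant. In particular, the Ehlers--Kundt conjecture holds on closed manifolds, even without assuming a parallel vector field.
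\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Closed Riemannian Einstein $4$-manifolds are far from being classified. They are well understood, however, when the self-dual Weyl tensor has a repeated eigenvalue: in the Hermitian case, the only non-K\"ahler examples are the Page and Chen--LeBrun--Weber metrics \cite{Der,LeB}. The corresponding Lorentzian condition is that the metric be \emph{algebraically special}, that is, of Petrov type II, D, III, N or O at each point. This class contains the Kerr, Robinson--Trautman and Kundt metrics and all pp-waves. Its local solutions depend on arbitrary functions and are not known in general \cite{SKMHH}. We will see that almost none of them can live on a closed manifold.

A \emph{spacetime} is here a connected $C^\infty$ Lorentzian $4$-manifold of signature $(-+++)$. It is Einstein if $\mathrm{Ric}=\Lambda g$, and vacuum if moreover $\Lambda=0$.

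\subsection{Known results}

\subsubsection*{Constant curvature}
Closed Lorentzian manifolds of constant curvature are complete, by Carri\`ere \cite{Car} and Klingler \cite{Kli}. In dimension $4$ they are all flat. Completeness was recently extended to closed locally symmetric spaces, see \cite{All}.

\subsubsection*{Parallel fields}
A Brinkmann spacetime is one with a parallel lightlike vector field $V$. In the vacuum case it is a pp-wave, locally of the form
\begin{equation}\label{pp}
g=2\,du\,dv+H(u,x,y)\,du^2+dx^2+dy^2,\qquad H_{xx}+H_{yy}=0,\quad V=\partial_v .
\end{equation}
It is a \emph{plane wave} if $H$ has degree at most $2$ in $(x,y)$, or equivalently if the curvature is parallel along $V^\perp$. Leistner and Schliebner \cite{LS} proved that closed pp-waves are complete, and that the Ricci-flat ones are plane waves. Mehidi and Zeghib \cite{MZ} proved that all closed Brinkmann manifolds are complete. Both works require $V$ to be defined on the closed manifold itself.

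\subsubsection*{The Ehlers--Kundt conjecture}
Ehlers and Kundt \cite{EK} conjectured that a complete vacuum pp-wave is a plane wave, whatever its topology. On $\R^4$ this is true for polynomial $H$ \cite{FS}, and false in general, as shown by Cairo \cite{Cai}.

\subsection{Two examples}

\begin{example}[The exponential wave]\label{exE}
Let $\bE$ be $\R^4$ with the metric \eqref{pp} for $H=e^x\cos y$. Its isometries include the translations in $(u,v)$, the map $y\mapsto y+2\pi$, and
\[
(u,v,x,y)\mapsto(\lambda u,\ \lambda^{-1}v,\ x-2\log\lambda,\ y).
\]
Choose $\lambda>1$ so that $\mathrm{diag}(\lambda,\lambda^{-1})$ preserves a lattice of the $(u,v)$-plane. The quotient is a closed vacuum spacetime, diffeomorphic to the product of a hyperbolic torus bundle by a circle. It is not a plane wave. It is incomplete, since the geodesics with $\dot u=1$ and $y=0$ satisfy $\ddot x=e^x/2$.
\end{example}

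\begin{example}[The Lorentzian Page metric]\label{exP}
For $\Lambda>0$, put
\begin{equation}\label{page}
g=2(1+s^2)\,du\,dv+\frac{ds^2}{Q}+Q\,(d\phi+2u\,dv)^2,\qquad
Q=\frac{\Lambda}{3}\cdot\frac{3-6s^2-s^4}{1+s^2}.
\end{equation}
Here $|s|\le s_0$, where $s_0^2=2\sqrt3-3$, and $\phi$ has period $4\pi/|Q'(s_0)|$. Then $(s,\phi)$ are polar coordinates on a sphere, and $g$ is a smooth metric on $\bP=\R^2\times\mathbb S^2$. It is Einstein of type D, being a non-expanding member of the Pleba\'nski--Demia\'nski family \cite{PD}.

Take a flat Lorentzian torus for which the integral of $2\,du\wedge dv$ is a multiple of the period of $\phi$. This form is the curvature of a circle bundle, and \eqref{page} defines a metric on the associated $\mathbb S^2$-bundle. So $\bP$ has closed quotients, among them $\mathbb T^2\times\mathbb S^2$.

The space $\bP$ is complete. Indeed, $p_\phi$ is constant along a geodesic, and the momenta $\pi_1=p_u$ and $\pi_2=p_v-2up_\phi$ satisfy
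\[
\dot\pi_1=\frac{2p_\phi}{1+s^2}\,\pi_1,\qquad \dot\pi_2=-\frac{2p_\phi}{1+s^2}\,\pi_2 .
\]
They grow at most exponentially and their product is constant. By conservation of $g(\dot\gamma,\dot\gamma)$, the momentum along the sphere is bounded.
\end{example}

Neither metric is new. The first belongs to the classical lists of pp-waves with symmetries \cite{EK,SKMHH}. The second is the near-horizon geometry of the Kerr--de Sitter solution with a triple horizon \cite{KL}. We do not know an earlier occurrence of their closed quotients. The first quotient is modelled on the Sol constructions of \cite{DZ}, and the second on the work of Page \cite{Pag}.

\subsection{The classification}

\begin{theorem}\label{main}
Let $(M,g)$ be a closed Einstein spacetime which is algebraically special at every point. Then exactly one of the following holds.
\begin{enumerate}
\item $\Lambda=0$, and every point at which the curvature is non-zero has a neighbourhood isometric to an open subset of a plane wave.
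\item $\Lambda=0$, and the universal cover of $M$ is homothetic to $\bE$. In this case $M$ is incomplete.
\item $\Lambda>0$, and the universal cover of $M$ is isometric to $\bP$. In this case $M$ is complete.
\end{enumerate}
\end{theorem}

We assume neither completeness nor analyticity. The Petrov type may vary from point to point, and the repeated principal null direction need not extend continuously across the zeros of the Weyl tensor.

\begin{corollary}[Ehlers--Kundt on closed manifolds]
A closed, complete, algebraically special vacuum spacetime is locally a plane wave wherever it is not flat. In particular, a complete vacuum pp-wave which covers a closed manifold is a plane wave.
\end{corollary}

\begin{corollary}
A closed algebraically special Einstein spacetime has $\Lambda\geq0$, and has no point of type II or III. For each $\Lambda>0$, all such spacetimes have the same universal cover.
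\end{corollary}

\subsubsection*{Completeness}
Example \ref{exE} shows that Carri\`ere's theorem does not extend from flat to Ricci-flat manifolds. It also shows that both conclusions of \cite{LS}, and hence the theorem of \cite{MZ}, fail in vacuum when $V$ is only defined up to a constant factor. By Theorem \ref{main}, $\bE$ is the only obstruction to the plane wave conclusion.

\subsubsection*{What is not covered}
Case (1) is a local statement. We do not classify closed plane waves, for which see \cite{HKMZ}. We do not decide whether they are all complete when $V$ is not globally defined. Nothing is said about type I.

\subsection{Organization of the article}
The curvature singles out vector fields on open subsets of $M$. Their flows can neither expand the volume indefinitely nor make an invariant drift. Poincar\'e recurrence is a familiar tool for isometry groups, as in \cite{Fra}; here it is applied to these flows.

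Section \ref{s2} sets this up. Sections \ref{s3} and \ref{s4} treat nilpotent Weyl tensors and lead to cases (1) and (2). Section \ref{s5} derives the equations common to types II and D. Section \ref{s6} excludes type II, and Section \ref{s7} leads to case (3).

\section{Null frames and recurrence}\label{s2}

After passing to a finite cover, we assume that $M$ is oriented and time-oriented. We fix an auxiliary Riemannian metric $h$ and write $W$ for the Weyl tensor.

\subsection{The GHP equations}
We apply the formalism of Geroch, Held and Penrose to $-g$, with the conventions of \cite[\S4.12]{PR}, and put $\Pi=\Lambda/6$. Let $(l,n,m,\bar m)$ be a null frame. The real plane spanned by $m,\bar m$ is the \emph{screen}. The weighted derivatives along the frame are $\tho,\tho',\eth,\eth'$.

The quantities $\kappa,\sigma,\rho,\tau,\Psi_k$ have types $\{3,1\}$, $\{3,-1\}$, $\{1,1\}$, $\{1,-1\}$, $\{4-2k,0\}$. When $l$ is multiplied by $\lambda>0$, a quantity of type $\{p,q\}$ is multiplied by $\lambda^{(p+q)/2}$. The Ricci and Bianchi identities are
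\begin{align}
\eth\rho-\eth'\sigma&=(\rho-\bar\rho)\tau+(\bar\rho'-\rho')\kappa-\Psi_1,\tag{R1}\\
\tho\rho-\eth'\kappa&=\rho^2+\sigma\bar\sigma-\bar\kappa\tau-\kappa\tau',\tag{R2}\\
\tho\sigma-\eth\kappa&=(\rho+\bar\rho)\sigma-(\tau+\bar\tau')\kappa+\Psi_0,\tag{R3}\\
\tho\tau-\tho'\kappa&=(\tau-\bar\tau')\rho+(\bar\tau-\tau')\sigma+\Psi_1,\tag{R4}\\
\eth\tau-\tho'\sigma&=\tau^2-\rho'\sigma-\bar\sigma'\rho+\kappa\bar\kappa',\tag{R5}\\
\tho'\rho-\eth'\tau&=\rho\bar\rho'+\sigma\sigma'-|\tau|^2-\kappa\kappa'-\Psi_2-2\Pi,\tag{R6}
\end{align}
and, for $1\le k\le4$,
\begin{equation}\tag{B$_k$}
\tho\Psi_k-\eth'\Psi_{k-1}=(k-1)\sigma'\Psi_{k-2}-k\tau'\Psi_{k-1}+(5-k)\rho\Psi_k-(4-k)\kappa\Psi_{k+1}.
\end{equation}
Put $K=(\bar\tau-\tau')\eth+(\tau-\bar\tau')\eth'$, which is the derivative along a real vector field in the screen, also denoted $K$. Put $\Theta=\kappa\kappa'-\tau\tau'+\Psi_2-\Pi$. On quantities of type $\{p,q\}$,
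\begin{align}
[\tho,\tho']&=K-p\Theta-q\bar\Theta,\tag{C1}\\
[\tho,\eth]&=\bar\rho\eth+\sigma\eth'-\bar\tau'\tho-\kappa\tho'
-p(\rho'\kappa-\tau'\sigma+\Psi_1)-q(\bar\sigma'\bar\kappa-\bar\rho\bar\tau'),\tag{C2}\\
[\eth,\eth']&=(\bar\rho'-\rho')\tho+(\rho-\bar\rho)\tho'+p\Xi-q\bar\Xi,\tag{C3}
\end{align}
where $\Xi=\rho\rho'-\sigma\sigma'+\Psi_2-\Pi$. Each equation has a primed version, in which $\Psi_k$ becomes $\Psi_{4-k}$ and $(p,q)$ becomes $(-p,-q)$. Conjugation exchanges $\eth$ with $\eth'$ and $p$ with $q$.

Suppose that the first non-zero component on an open set is $\Psi_k$, with $k\ge2$. The Bianchi identities give $\kappa=\sigma=0$, which is the easy half of the Goldberg--Sachs theorem. So the $l$-lines are geodesics, and
\begin{equation}\label{peel}
\tho\rho=\rho^2,\qquad \tho\Psi_k=(5-k)\rho\Psi_k .
\end{equation}
Along such a geodesic, with affine parameter $r$, we always use a frame in which $l=\partial_r$ and $\tho=d/dr$. A geodesic vector field $l$ has divergence $-2\Re\rho$.

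Call $\eta$ \emph{$\tho$-constant} if $\tho\eta=0$. When $\kappa=\sigma=\rho=\Psi_1=0$, (C2) shows that $\eth$ and $\eth'$ preserve this property.

\subsection{Consequences of compactness}

\begin{fact}\label{volume}
Let $X$ be a smooth vector field on a manifold of finite volume. The set of points whose forward orbit is complete, with Jacobian tending to infinity, has measure zero. If $X$ is forward complete and divergence free, then almost every point is recurrent.
\end{fact}

\begin{proof}
The flow is injective. Apply Fatou's lemma and Poincar\'e's theorem.
\end{proof}

\begin{fact}\label{decay}
Let $\gamma$ be a geodesic tangent to $l$ which cannot be extended to the finite parameter $r_0$. Let $k\in\{3,4\}$. Assume either that $\Psi_j=0$ for $j<k$ along $\gamma$, or that the splitting into the screen and its orthogonal stays in a compact set of splittings. Then $\Psi_k=O(|r-r_0|^{k-2})$.
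\end{fact}

\begin{proof}
Since $M$ is closed, a geodesic of $h$-speed $v$ exists for a time at least $c/v$. Hence $|\dot\gamma|_h\ge c/|r-r_0|$. Under either assumption, $\Psi_k$ is bounded when $l$ is rescaled to have $h$-norm $1$. Rescaling back gives the estimate.
\end{proof}

\begin{fact}\label{rec}
Let $U$ have finite volume and carry a null frame, defined up to boosts and rotations of the screen, with $\kappa=\sigma=\rho=0$. Assume that $\Psi_k$ is $\tho$-constant and nowhere zero, for $k=3$ or $4$, and that the $l$-geodesics are complete and stay in $U$. Then $\tho^2\eta=0$ implies $\tho\eta=0$, for every weighted quantity $\eta$ on $U$.
\end{fact}

\begin{proof}
Normalize $l$ by $|\Psi_k|=1$. This gives a complete, geodesic, divergence free vector field, and turns $|\eta|$ into a continuous function. This function tends to infinity along every orbit on which $\tho\eta\neq0$. By Fact \ref{volume}, there is no such orbit.
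\end{proof}

Finally, the Euler characteristic of $M$ vanishes, so the Gauss--Bonnet formula \cite{Ave} reads
\begin{equation}\label{GB}
\int_M\Big(W_{abcd}W^{abcd}+\tfrac83\Lambda^2\Big)\,d\mathrm{vol}=0 .
\end{equation}

\section{Nilpotent Weyl tensors}\label{s3}

In this section and the next, every point is of type III, N or O. Then $W_{abcd}W^{abcd}=0$, so $\Lambda=0$ by \eqref{GB}.

Let $U$ be the set of points of type III if it is non-empty, and the set of points of type N otherwise. It is open. Take $l$ along the repeated principal direction, and let $\Psi_k$ be the first non-zero component.

\begin{lemma}
On $U$ we have $\rho=0$, and the $l$-geodesics are complete and stay in $U$.
\end{lemma}

\begin{proof}
Along an $l$-geodesic, \eqref{peel} gives two possibilities. Either $\rho=0$ and $\Psi_k$ is constant, or $\rho=-1/(r+c)$ and $\Psi_k$ is a non-zero multiple of $(r+c)^{k-5}$. In both cases $\Psi_k$ does not tend to $0$ at a finite parameter, so the geodesic stays in $U$. By Fact \ref{decay}, it is complete in the first case. In the second, it is complete in a direction in which $|r+c|$ increases.

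On $\{\rho\neq0\}$, normalize $l$ by $|\Psi_k|=|\rho|^{5-k}$. This is a geodesic vector field whose flow has Jacobian $|r+c|^2/|c|^2$. Fact \ref{volume}, applied to $\pm l$, shows that this open set is empty.
\end{proof}

Equations (R4), (R5) and (R6) now read
\begin{equation}\label{tau}
\tho\tau=0,\qquad \eth\tau=\tau^2,\qquad \eth'\tau=|\tau|^2 .
\end{equation}

\begin{lemma}
There is no point of type III.
\end{lemma}

\begin{proof}
Otherwise $k=3$, and the condition $\Psi_4=0$ determines $n$ on $U$. By (B$_2'$) and (B$_4$), $\eth\Psi_3=2\tau\Psi_3$ and $\eth'\Psi_3=4\tau'\Psi_3$. In particular $\tau'$ is $\tho$-constant. By (R5$'$) and (R6$'$),
\[
\tho\sigma'=\eth'\tau'-\tau'^2,\qquad \tho\rho'=\eth\tau'-|\tau'|^2 .
\]
The right-hand sides are $\tho$-constant, so they vanish by Fact \ref{rec}.

Applying (C3) to $\Psi_3$ gives $|\tau|^2=2|\tau'|^2$. Applying $\eth$ to this identity gives $\tau|\tau|^2=2\bar\tau'|\tau'|^2$. Hence $\tau=\tau'=0$. Now (R4$'$) says that $\tho\kappa'=-\Psi_3$, which contradicts Fact \ref{rec}.
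\end{proof}

\begin{lemma}
We have $\tau=0$ on $U$.
\end{lemma}

\begin{proof}
We work on $\{\tau\ne0\}$, which is a union of $l$-geodesics. Consider the null rotation $m\mapsto m+\bar c\,l$, $n\mapsto n+cm+\bar c\bar m+|c|^2l$. Since $\kappa=\sigma=\rho=0$, it leaves $\tau$ unchanged, and replaces $\tho'\tau$ by
\[
\big(\tho'+c\eth+\bar c\eth'+|c|^2\tho-c\tau+\bar c\bar\tau\big)\tau=\tho'\tau+2\bar c|\tau|^2 .
\]
So there is a unique direction $n$ for which $\tho'\tau=0$. For this choice, (C1) and \eqref{tau} give
\[
0=[\tho,\tho']\tau=2|\tau|^2(\tau-\bar\tau').
\]
Thus $\tau=\bar\tau'$ and $K=0$. Then (C1) gives $\tho\tho'\Psi_4=-4|\tau|^2\Psi_4$. The right-hand side is non-zero and $\tho$-constant, which contradicts Fact \ref{rec}.
\end{proof}

We have shown that the line field spanned by $l$ is parallel on $U=\{W\ne0\}$. Since the curvature is of type N, it is locally spanned by a parallel vector field. So $g$ is locally of the form \eqref{pp} on $U$.

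\section{The pp-wave region}\label{s4}

In coordinates \eqref{pp}, put $z=x+iy$ and $F=\partial_z^2H$. This function is holomorphic in $z$, and it is the only curvature component. An oriented change of such coordinates is affine in $u$ and has the form $z\mapsto e^{i\theta}z+b(u)$, with $\theta$ constant. It multiplies $F$ by a constant. Therefore
\[
Y=\nabla\log|F|\qquad\text{and}\qquad Y^*=\nabla\arg F
\]
are well defined on $U$. They are divergence free, tangent to the leaves $\{u=\mathrm{const}\}$, and invariant under $\partial_v$. They have length $|\chi|$, where $\chi=F_z/F$.

Let $U_1=\{\chi\ne0\}$. If $U_1$ is empty, we are in case (1) of Theorem \ref{main}. From now on we assume that it is not.

\subsection{Paths in the leaves}
The coordinates can be continued along any path in a leaf. Given a point of $U$, call a path in the $z$-plane \emph{admissible} if it lifts to a path in the leaf issuing from that point. The $\partial_v$-lines in $U$ are complete, so admissibility only depends on the line through the point. For the same reason, over an admissible path we may prescribe $\dot v$ to be any continuous function of time.

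The lift which is $h$-orthogonal to $\partial_v$ has $h$-length at most $C\ell$, where $\ell$ is the Euclidean length of the path. Along it, $|\partial_v|_h$ changes by a factor at most $e^{C\ell}$. Here and below, $C$ denotes a constant depending only on $(M,g,h)$. The function $f=|F|\,|\partial_v|_h^2$ is comparable to $|W|_h$. It follows that a path of finite length remains admissible as long as $F$ does not tend to $0$.

Let $f^*$ be the supremum of $f$ on each $\partial_v$-line. It is positive and bounded. The $h$-orthogonal lifts carry entire lines onto entire lines, and $\nabla W$ is bounded. Hence
\begin{equation}\label{star}
|\chi|\,f^*\le C,\qquad
\Big|\log\frac{f^*(z_1)}{f^*(z_0)}-\log\frac{|F(z_1)|}{|F(z_0)|}\Big|\le C\ell
\end{equation}
for an admissible path of length $\ell$ from $z_0$ to $z_1$. In particular $f^*$ is uniformly Lipschitz along admissible paths.

\begin{lemma}\label{L2}
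The field $Y$ is forward complete in $U$, and $\int_U|\chi|^2\,d\mathrm{vol}<\infty$.
\end{lemma}

\begin{proof}
Along an orbit of $Y$, let $\mathcal E(t)=\int_0^t|\chi|^2$. This is the increase of $\log|F|$. The projected path has length at most $\sqrt{t\mathcal E(t)}$. By \eqref{star}, $\mathcal E\le C\sqrt{t\mathcal E}+c$, where $c$ depends on the starting point. Thus
\[
\mathcal E(t)\le C^2t+2c .
\]
So the length is finite in finite time, while $|F|$ increases. This proves forward completeness.

The flow preserves the finite volume of $U$. Averaging $\min(|\chi|^2,N)$ along orbits and letting $t\to\infty$ shows that its integral is at most $C^2\mathrm{vol}(U)$, for every $N$.
\end{proof}

\begin{lemma}
On $U_1$ we have $\partial_z\chi=0$.
\end{lemma}

\begin{proof}
On $U_1$, the fields $Y$ and $Y^*$ span a spacelike plane. Lift the straight lines of the $z$-plane tangentially to it. This defines a local flow on the circle bundle of this plane. In coordinates, $\dot z=e^{i\theta}$, the angle $\theta$ and $u$ are constant, and $\dot v$ does not depend on $v$. So the flow preserves $d\mathrm{vol}\,d\theta$.

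Given a point of $U_1$, let $\Delta$ be the largest open disc around it, in the $z$-plane, whose radii are all admissible. On $\Delta$ the function $F$ is holomorphic and has no zero, and almost every radius avoids the zeros of $\chi$. By Lemma \ref{L2} and Fubini's theorem, for almost every point, $|\chi|^2$ is integrable on the bounded subsets of $\Delta$.

Fix such a point and suppose that $\Delta\ne\C$. Then $F\to0$ along the radius ending at some $z_0\in\partial\Delta$. Since $f^*$ is Lipschitz and comparable to $|F|$ on $\Delta$, we get $|F(z)|\le c|z-z_0|$. On each ray from $z_0$ in a small sector contained in $\Delta$, the Cauchy--Schwarz inequality gives
\[
\Big(\log\frac1r-c'\Big)^2\le \log\frac{r_1}{r}\int_r^{r_1}|\chi|^2\,t\,dt
\]
for small $r$, with $r_1$ and $c'$ fixed. So $|\chi|^2$ is not integrable on the sector, a contradiction.

Hence $F$ is an entire function without zeros. It has exponential type by \eqref{star}, so $\log F$ is affine. The lemma follows by continuity.
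\end{proof}

\subsection{The exponential wave}

\begin{proposition}
The universal cover of $M$ is homothetic to $\bE$.
\end{proposition}

\begin{proof}
On $U_1$ we can write locally $F=e^{\alpha(u)z+b(u)}$. The set $U_1$ is invariant under $Y$, and $|F|$ grows exponentially along the orbits. The function $|\alpha'|^2/|F|$ does not depend on the coordinates, and tends to $0$ along each orbit. By recurrence it vanishes, so $\alpha$ is locally constant.

After a rotation and a $u$-dependent translation of $z$, and a translation of $v$, we have
\[
H=\Re\big(e^{\alpha z}+\beta(u)z\big),\qquad \alpha>0 .
\]
The only translations of $z$ preserving this form are constant. So $|\beta|/|F|$ is also a well defined function, and it vanishes for the same reason. After a homothety, a given component of $U_1$ is thus locally isometric to $\bE$.

This component is closed. Consider a geodesic segment which lies in it except possibly for its endpoint, and develop it in $\bE$. The parallel vector $\partial_v$ has a non-zero limit in $TM$, so $|F|$ is bounded along the segment. Hence $\ddot z=\frac12\dot u^2\nabla H$ is bounded, and $z$ converges. Then $F$ and $F_z$ have non-zero limits, so the endpoint belongs to $U_1$. Therefore $U_1=M$.

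Let $L=|F|^{1/2}\partial_v$, and let $L'$ be the lightlike vector orthogonal to $Y$ and $Y^*$ with $g(L,L')=1$. Declaring $(L,L',Y,Y^*)$ orthonormal defines a Riemannian metric which is preserved by local isometries. It is analytic, and it is complete on $\widetilde M$ and on $\bE$, because both cover closed manifolds. So a local isometry between these two simply connected spaces extends to a global one.
\end{proof}

\section{Types II and D}\label{s5}

From now on, the open set $\cO$ of points of type II or D is assumed non-empty.

\subsection{The canonical frame}
On $\cO$, the self-dual Weyl operator has a simple eigenvalue. Its eigenline determines a smooth splitting of $TM$ into a Lorentzian plane, spanned by $l$ and $n$, and a screen. In this frame
\[
\Psi_1=\Psi_3=0,\qquad \Psi_0\Psi_4=0,\qquad \psi:=\Psi_2\ne0 .
\]
The function $\psi$ is bounded and tends to $0$ at $\partial\cO$. We replace $\cO$ by a finite cover on which $l$ and $n$ are distinguished and $w=\psi^{-1/3}$ is single valued. The volume of $\cO$ is finite, and the subsets on which $w$ is bounded are relatively compact.

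Let $\Omega=\{\Psi_4\neq0\}$ and $\Omega'=\{\Psi_0\ne0\}$, and let $D$ be the interior of the complement of their union. The set $\Omega\cup\Omega'\cup D$ is dense. We have $\kappa=\sigma=0$ on $\Omega\cup D$, and $\kappa'=\sigma'=0$ on $\Omega'\cup D$. The Bianchi identities give, everywhere on $\cO$,
\begin{gather}
\tho w=-\rho w,\qquad \tho'w=-\rho'w,\qquad \eth w=-\tau w,\qquad \eth'w=-\tau'w,\label{dw}\\
\tho\Psi_4=\rho\Psi_4+3\sigma'\psi,\qquad \eth\Psi_4=\tau\Psi_4+3\kappa'\psi .\label{dpsi}
\end{gather}
Note that $Kw=(|\tau'|^2-|\tau|^2)w$.

Let $\cG$ be the open set where $\Psi_4$ does not vanish to infinite order. It contains $\Omega$ as a dense subset.

\subsection{Along the null geodesics}

\begin{lemma}\label{II}
On $\cG$ we have $\rho=\sigma'=0$, the quantities $\Psi_4,\kappa',\rho'$ are $\tho$-constant, and
\begin{equation}\label{K}
Kw=0,\qquad K\Psi_4=-4\Theta\Psi_4,\qquad K\kappa'=-(3\Theta+\bar\Theta)\kappa' .
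\end{equation}
\end{lemma}

\begin{proof}
Denote $\tho$ by a dot, and put $x=\eth'w$ and $y=\eth'x$. On $\cG$, equations (R2), (R5$'$), \eqref{dpsi} and (C2) give
\begin{equation}\label{rad}
\ddot w=0,\qquad (w\sigma')\dot{}=-y,\qquad (w\Psi_4)\dot{}=3\sigma'w^{-2},\qquad
[\tho,\eth']=\rho\eth'-\tau'\tho+p\rho\tau' .
\end{equation}

\underline{Step 1: $\rho=0$.} We integrate these equations where $\rho\neq0$, as is classical \cite[Ch.~29]{SKMHH}. The commutator applied to $w$ and to $\dot w$ gives
\[
\dot x=\eth'\dot w,\qquad w^2\ddot x+w\dot w\dot x-\dot w^2x=0 .
\]
So $x=Aw+B/w$, where $A$ and $B$ are $\tho$-constant with $p=-1$. For any such quantity $T$, the commutator gives $w\eth'T=-T(Aw-B/w)+c$, with $\dot c=0$. Substituting in $y=\eth'(Aw+B/w)$, we find $y=c_1+c_2/w^2$. Integrating \eqref{rad} twice shows that, along each $l$-geodesic, $w\Psi_4$ is a polynomial of degree at most $3$ in $1/w$.

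Consider a maximal $l$-geodesic through a point of $\Omega$ where $\rho\ne0$. Along it, $w$ is affine in $r$ and $\Psi_4$ has only zeros of finite order. So it stays in $\cG$. If it were incomplete in both directions, Fact \ref{decay} would give the cubic two distinct double roots. It is therefore complete in one direction. Normalize $l$ by $|\dot w|=1$. The Jacobian of its flow is proportional to $|w|^2$, which contradicts Fact \ref{volume}.

\underline{Step 2: $\Psi_4$ is $\tho$-constant.} Now $w$, $x$ and $y$ are $\tho$-constant, so $\Psi_4$ is a polynomial of degree at most $2$ in $r$. As before, each maximal $l$-geodesic through a point of $\Omega$ stays in $\cG$ and is complete in at least one direction.

Consider the vector fields $\pm|\Psi_4|^{1/2}\,l$ on $\Omega$. Beyond the last zero of $\Psi_4$, in a complete direction, their orbits are forward complete. Their Jacobian is proportional to $|\Psi_4|^{1/2}$. If $\Psi_4$ were non-constant on an open set of geodesics, this would contradict Fact \ref{volume}.

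So $\dot\Psi_4=0$. By \eqref{dpsi}, $\sigma'=0$ and $\dot\kappa'=0$. By Fact \ref{decay}, the $l$-geodesics in $\Omega$ are complete.

\underline{Step 3.} Fact \ref{rec} now applies on $\Omega$. For $\eta=w$, $\Psi_4$ or $\kappa'$, (C1) shows that $\tho\tho'\eta=(K-p\Theta-q\bar\Theta)\eta$, which is $\tho$-constant. So it vanishes. This gives \eqref{K} and $\dot\rho'=0$.
\end{proof}

The primed statement holds on $\Omega'$.

On $D$, the spinor $w\,o_{(A}\iota_{B)}$ is a Killing spinor \cite{WP}. Its divergence
\[
\xi=w(\rho'l-\rho n-\tau'm+\tau\bar m),
\]
taken up to a constant factor, is a complex Killing field \cite{HS}. Hence $\bar\xi w=0$. The real part of this equation is the known identity $|\tau|=|\tau'|$. Using (R5), (R5$'$) and (C1), we conclude that on all of $\cO$,
\begin{equation}\label{all}
\sigma=\sigma'=0,\qquad \eth^2w=\eth'^2w=0,\qquad |\tau|=|\tau'|,\qquad \tho\tho'w=\tho'\tho w .
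\end{equation}

\subsection{Along the screen}
Put $\zeta=\tho w$ and $t=\tho'\tho w$, and let
\[
\bu=(\zeta,\ \eth'\zeta,\ t),\qquad \bu'=(\zeta',\ \eth\zeta',\ t).
\]
A \emph{screen curve} is a curve in $\cO$ tangent to the screen.

\begin{lemma}\label{prop}
If $\bu$ vanishes at one point of a screen curve, it vanishes along the whole curve. The same holds for $\bu'$. If $\cO=D$ and $\bu=\bu'=0$ at one point, then $\bu=\bu'=0$ on the component of that point.
\end{lemma}

\begin{proof}
Write $O(\bu)$ for a quantity bounded by a multiple of $|\bu|$, locally uniformly in $\cO$. We show that $\eth\bu$ and $\eth'\bu$ are $O(\bu)$. By density it is enough to do so on $\Omega$, $\Omega'$ and $D$. On $\Omega$ we have $\bu=0$.

On $D$ we have $\kappa=0$ and $\tho\zeta=0$. On $\Omega'$ we have $\rho'=0$, so $\tho'w$, $\tho'\eth'w$ and $t$ vanish. In both cases the terms involving $\kappa$ or $\tho\zeta$ drop out of the following computations.

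By (R1), $\eth\zeta=\bar\rho\tau w=O(\bu)$. By (C3), $\eth\eth'\zeta=\eth'\eth\zeta+[\eth,\eth']\zeta=O(\bu)$. The conjugate of (C2) applied to $w$ gives $\tho\eth'w=\eth'\zeta$. Applied to $\eth'w$, together with $\eth'^2w=0$, it gives $\eth'\eth'\zeta=O(\bu)$.

It remains to treat $t$ on $D$. There $\eth'\zeta'=-\bar\rho'\eth'w$ and $\tho\rho'=O(\bu)$. Hence
\[
\eth t=\tho'\eth\zeta-[\tho',\eth]\zeta=O(\bu),\qquad
\eth't=\tho\eth'\zeta'-[\tho,\eth']\zeta'=O(\bu).
\]
Gronwall's lemma gives the first two statements.

On $D$, the quantities
\[
\tho\eth'\zeta=[\tho,\eth']\zeta,\qquad \tho'\eth'\zeta=\eth't+[\tho',\eth']\zeta,\qquad \tho t=[\tho,\tho']\zeta
\]
are also $O(\bu)$, while $\tho't=[\tho',\tho]\zeta'=O(\bu')$. With the primed estimates, this bounds all derivatives of $(\bu,\bu')$ by a multiple of its norm.
\end{proof}

Let $d_S$, $\nabla_S$ and $\mathrm{Hess}_S$ be the differential, gradient and Hessian along the screen, defined by $\eth$ and $\eth'$. Let $g_S$ be the positive metric of the screen.

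\begin{lemma}\label{profile}
Suppose that $\bu=0$ and $d_Sw\ne0$ at some point. There are constants $c\in\C$, with $|c|=1$, and $a,\varepsilon,\mu\in\R$, such that along every screen curve from this point
\[
w=cZ,\quad Z=s+ia,\quad s\in\R,\qquad |\nabla_Ss|^2=Q(s),\qquad \mathrm{Hess}_S\,s=\tfrac12Q'(s)\,g_S .
\]
Here $c^{-3}=\mu-ia(\varepsilon-\frac43\Lambda a^2)$ and $Q=P/|Z|^2$, with
\[
P(s)=\varepsilon(s^2-a^2)+2\mu s-\Lambda\big(\tfrac13s^4+2a^2s^2-a^4\big).
\]
\end{lemma}

\begin{proof}
Along the curve $\bu=0$, so (R6) and (C3) give
\begin{equation}\label{trace}
\eth'\eth w=\eth\eth'w=-w\big(|\tau|^2-\tau\tau'+\psi+2\Pi\big).
\end{equation}
With \eqref{all}, this is a closed system of ordinary differential equations for $(w,d_Sw)$.

The identity $|\eth w|=|\eth'w|$ says that, at the initial point, $d_Sw$ is $c$ times a real covector, with $|c|=1$. Differentiating this identity shows that $\eth'\eth w/c$ is real there. Write $w=c(s+ia)$ and $c^{-3}=\mu+i\mu'$. The stated formulas solve the system precisely when
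\[
Q'=\frac QZ-\frac Q{\bar Z}-\frac{2c^{-3}}{Z^2}-4\Pi Z .
\]
The real part of this equation gives $Q=2\Re(c^{-3}/Z)-2\Pi s^2+k$, where $k$ is fixed by the initial value of $|\nabla_Ss|$. The imaginary part is then equivalent to $\mu'=-a(k+2\Pi a^2)$, which does not involve $s$. It holds at the initial point, hence everywhere. Setting $k=\varepsilon-10\Pi a^2$ gives the formulas.
\end{proof}

Since $\psi$ is bounded, $Z$ stays away from $0$. Since $Q=O(1+s^2)$, a screen curve of finite length stays in a compact subset of $\cO$.

A screen curve of unit speed which follows $\pm\nabla_Ss$ will be called a \emph{meridian}. Along it, $s$ runs over a component $I$ of $\{Q>0\}$. An endpoint of $I$ which is a simple root of $Q$ is reached in finite time, at a point which we call a \emph{pole}.

We have $sP'-P=|Z|^2(\varepsilon-\Lambda|Z|^2)$. Together with \eqref{trace}, this shows that at any root of $Q$,
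\begin{equation}\label{root}
sQ'=\varepsilon-\Lambda|Z|^2,\qquad \psi+2\Pi=-\frac{Q'}{2Z},\qquad \Re\psi-\Pi=-\frac{\varepsilon}{2|Z|^2}.
\end{equation}

\begin{lemma}\label{sphere}
In Lemma \ref{profile}, assume that $\varepsilon=0$ and that $I=(s_1,s_2)$ is bounded.
\begin{enumerate}
\item We have $\Lambda>0$, $a\ne0$ and $s_1<0<s_2$, and both roots are simple. At the poles,
\[
\psi=\frac\Lambda6-i\frac{\Lambda a}{2s_j}.
\]
The number $\max_j|s_j/a|$ is at least $s_0$, with equality if and only if $\mu=0$.
\item If moreover $\bu'=0$, then $\mu=0$, and the meridians from a pole fill an immersed sphere tangent to the screen.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $P''=-4\Lambda|Z|^2$, a bounded $I$ forces $\Lambda>0$. If $a=0$, then $0$ is an endpoint of $I$ and $\psi$ is unbounded. So $a\neq0$, and $P$ is strictly concave with $P(0)>0$. The value of $\psi$ comes from \eqref{root}.

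The roots are the solutions of $\beta(s)=2\mu/\Lambda$, where $\beta(s)=s^3/3+2a^2s-a^4/s$. This function is increasing on each half-line, so both roots increase with $\mu$. For $\mu=0$ they are $\pm|a|s_0$.

(2) By Lemma \ref{prop}, $\rho=\rho'=0$ on all the meridians from the pole $s=s_1$. By (C3), the integrability tensor of the screen vanishes on them. So the component of their variation field orthogonal to the screen solves a homogeneous linear equation, and is zero.

The meridians thus sweep out a surface tangent to the screen, with metric $d\ell^2+j^2d\theta^2$, where $j=2\sqrt Q/|Q'(s_1)|$. They meet again at a single pole, where their direction turns at speed $|Q'(s_2)/Q'(s_1)|$. This number is therefore an integer. Starting from the other pole, so is its inverse. Hence it equals $1$, and the surface closes up smoothly.

By \eqref{root}, $Q'(s_j)=-\Lambda(s_j+a^2/s_j)$. So either $s_1=-s_2$ or $s_1=-a^2/s_2$. The second case is impossible, because
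\[
\beta(s)-\beta(-a^2/s)=\tfrac13(s+a^2/s)^3\ne0 .
\]
Thus $s_1=-s_2$, that is, $\mu=0$.
\end{proof}

\section{Type II does not occur}\label{s6}

\begin{proposition}\label{noII}
The sets $\Omega$ and $\Omega'$ are empty.
\end{proposition}

\begin{proof}
By symmetry, it is enough to treat $\Omega$. Suppose that it is non-empty. We have $\bu=0$ on $\overline\cG$. If $d_Sw$ vanished on an open subset of $\Omega$, then \eqref{trace} would give $\psi=-2\Pi$ there. Also \eqref{K} would give $\Theta=0$, that is, $\psi=\Pi$. This is impossible since $\psi\ne0$. So Lemma \ref{profile} applies at the points of a dense open subset of $\Omega$.

\underline{Step 1: $I$ is bounded for almost every such point.}
Where $d_Sw\ne0$, the form $d_Sw$ has real rank one. So it defines a unit vector field $e$ in the screen, up to sign. A vector field $X$ in the screen has divergence $\mathrm{tr}_S\nabla X+X\log|w|^2$, by \eqref{dw}. Along a meridian this gives
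\[
\mathrm{div}\,e=e\big(\log(|Z|^2\sqrt Q)\big).
\]
The Jacobian of the flow of $e$ is thus proportional to $|Z|\sqrt P$, which tends to infinity at an infinite end of $I$. Apply Fact \ref{volume} on the double cover which orients $e$.

\underline{Step 2: if $I$ is bounded, then $\varepsilon=0$.}
The field $K$ is orthogonal to the meridians, and $|K|=2|a|\sqrt Q/|Z|^2$. If $a=0$, then $K=0$, so $\Theta=0$ by \eqref{K}. But in this case $\Theta=-\varepsilon/2s^2$, so $\varepsilon=0$.

Suppose that $a\ne0$. On $\cG$, the derivative $\eth\Psi_4$ is given by \eqref{dpsi}, and (R3$'$) gives
\begin{equation}\label{kap}
\eth'\kappa'=(\tau'+\bar\tau)\kappa'-\Psi_4 .
\end{equation}
The derivatives along $K$ are given by \eqref{K}. Together they determine all the screen derivatives of $(\Psi_4,\kappa')$. Along the meridian we obtain
\begin{equation}\label{ode}
\big|d_S(\Psi_4,\kappa')\big|\le C\,|K|^{-1}\big|(\Psi_4,\kappa')\big| ,
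\end{equation}
where $C$ now depends on the meridian. So the pair $(\Psi_4,\kappa')$ does not vanish on the open meridian, which therefore stays in $\cG$. At a zero of $\Psi_4$ we have $K\Psi_4=0$ and $\eth\Psi_4\ne0$, so the zeros of $\Psi_4$ on the meridian are isolated.

Take a point of the meridian where $\Psi_4\ne0$. Its $K$-orbit is complete, and $s$, $|K|$ and $\Theta$ are constant along it. In a frame with $|l|_h=1$, the function $|\Psi_4|$ is bounded on this orbit, and \eqref{K} gives
\[
K\log|\Psi_4|=-4\Re\Theta+O(|K|).
\]
Hence $|\Re\Theta|\le C|K|$. Now let $s$ tend to an endpoint of $I$. Then $K\to0$ and $\tau\tau'\to0$, and \eqref{root} gives $\varepsilon=0$.

\underline{Step 3: the poles.}
Lemma \ref{sphere}(1) now applies on a dense subset of $\cG$. Since $\psi$ is bounded, the ratios $|s_j/a|$ are bounded below, so $\mu/a^3$ is bounded. As $|\mu+\frac43i\Lambda a^3|=1$, the parameters $(a,\mu)$ stay in a compact set on which $a\neq0$. Hence $w$ is bounded on $\cG$, and $\overline\cG$ is a compact subset of $\cO$. By continuity, Lemmas \ref{profile} and \ref{sphere}(1) describe $w$ at every point of $\overline\cG$.

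Near a pole, $|K|$ is comparable to the distance to the pole. By \eqref{ode}, $\Psi_4$ vanishes there to finite order at most. So both poles of the meridians of Step 2 belong to
\[
\cP=\{x\in\cG : d_Sw(x)=0\}.
\]
The screen Hessian of $s$ is non-degenerate on $\cP$. Also $\tho\tau'=0$, and $\tho'\tau'=0$ on $\cP$ by (R4$'$) and Lemma \ref{II}. Therefore $\cP$ is a surface tangent to $l$ and $n$.

On $\cP$ we have $\Re\psi=\Pi$ and $\Im\psi\ne0$. We also have $t=0$, and $\eth\zeta'=\tho'\eth w=0$ by (C2$'$). Thus, at a point of $\overline\cP$, the vanishing of $\zeta'$ implies that of $\bu'$.

\underline{Step 4: $\rho'=0$ on $\cG$.}
Let $x_0$ minimize $|\psi|$ on the compact set $\overline\cP$. We claim that $\zeta'(x_0)=0$. If $x_0\in\cP$, this is clear: $\Re\psi$ is constant on $\cP$, and $\Im\psi$ has a critical point at $x_0$.

Otherwise $x_0\notin\cG$, so $\Psi_4$ and $\kappa'$ vanish to infinite order at $x_0$. By (R2$'$), so does $\tho'^2w$. On the other hand, $\Re\,\tho'^k\psi=0$ on $\cP$ for all $k\ge1$, and hence at $x_0$. It follows that the rational function
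\[
r\longmapsto\Re\,\big(w(x_0)+r\zeta'(x_0)\big)^{-3}
\]
is constant, equal to $\Pi>0$. Letting $r\to\infty$ proves the claim.

By Lemma \ref{sphere}(2), $\mu=0$ at $x_0$. If $\mu$ were non-zero for one of the meridians of Step 2, then by Lemma \ref{sphere}(1) one of its poles would have a smaller value of $|\psi|$. So $\mu=0$ everywhere. Then $\psi$ is locally constant on $\cP$, and $\bu'=0$ on $\cP$. By Lemma \ref{prop} and density, $\bu'=0$ on $\cG$.

\underline{Step 5: conclusion.}
On $\cG$, equation (R2$'$) now reads
\[
\eth\kappa'=\tau\kappa'+\tau'\bar\kappa' .
\]
This holds on all of $\cO$, since $\kappa'=0$ outside $\cG$. Restrict it to the sphere which Lemma \ref{sphere}(2) provides through a point of $\Omega$. As $\kappa'$ has spin weight $-1$, this is a real-linear Cauchy--Riemann equation in the cotangent bundle of $\mathbb S^2$, which has degree $-2$. By the Carleman similarity principle, its only solution is zero \cite[App.~C]{MS}. Then \eqref{kap} gives $\Psi_4=0$ on the sphere, a contradiction.
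\end{proof}

\section{End of the proof of Theorem \ref{main}}\label{s7}

By Proposition \ref{noII}, $\cO=D$. The Killing spinor equation prolongs to a linear connection on a vector bundle over all of $M$ \cite{GS}. So the Killing spinor, and with it $w$, stays bounded along any compact path in $M$ up to the first point of $\partial\cO$. Since $w\to\infty$ at $\partial\cO$, this boundary is empty. After passing to a finite cover, $\cO=M$.

\begin{lemma}
We have $\rho=\rho'=0$ on $M$.
\end{lemma}

\begin{proof}
Consider a point where $|w|$ is maximal. The function $w$ is affine along the $l$-geodesics and the $n$-geodesics, so $\zeta=\zeta'=0$ at this point. These two geodesics therefore consist of maximum points, and $t=\tho'\zeta=0$.

The Hessian of $|w|^2$ at this point is semi-definite and vanishes on $(l,l)$, hence on $(l,\bar m)$. Since $\eth\zeta=\bar\rho\tau w=0$, this means that $\bar w\,\eth'\zeta=0$. So $\bu=0$, and likewise $\bu'=0$. Apply Lemma \ref{prop}.
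\end{proof}

The function $w$ is not constant. Otherwise \eqref{trace} would give $\psi=-\Lambda/3$, and the integrand $48\psi^2+\frac83\Lambda^2$ of \eqref{GB} would be positive.

By (C2), $w$ and $d_Sw$ are parallel along $l$ and $n$. So the differential system in the proof of Lemma \ref{profile} holds along every curve. Its conclusion holds on all of $M$, with a single set of constants. The minimum $s_1$ and the maximum $s_2$ of $s$ are roots of $Q$. They are simple, since a multiple root would give a stationary solution of the system.

The level $\Sigma=\{s=s_1\}$ is a closed Lorentzian surface tangent to $l$ and $n$. It is totally geodesic, because $\kappa$, $\kappa'$, $\tau$ and $\tau'$ vanish on it. Its curvature is therefore a fixed non-zero multiple of $\Re\psi-\Pi$, and so is constant. By the Gauss--Bonnet formula it is zero, and \eqref{root} gives $\varepsilon=0$. Lemma \ref{sphere} now yields $\Lambda>0$, $a\ne0$ and $\mu=0$. It also shows that the leaves of the screen are covered by the sphere with metric $ds^2/Q+Q\,d\phi^2$.

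It remains to recognize the metric. Since $\rho=\rho'=\sigma=\sigma'=0$, the screen foliation is totally geodesic. So its leaves are carried isometrically to one another along the orthogonal plane field. This transport preserves $s$, and hence acts by rotations.

Since $\kappa=\kappa'=0$ and $\tau+\bar\tau'=-\eth\log|Z|^2$, the restriction of $g/|Z|^2$ to the orthogonal plane is invariant along the leaves. It is the pull-back of a metric $g_0$ on $\Sigma$, homothetic to the induced one and thus flat. By (C1), the screen component of $[l,n]$ is $K=\pm2a|Z|^{-2}\partial_\phi$. Therefore
\[
g=(s^2+a^2)\,g_0+\frac{ds^2}{Q}+Q\,(d\phi+2aA)^2,
\]
where $dA$ is an area form of $g_0$. Rescaling $s$, $\phi$ and $g_0$, we may take $a=1$, which gives \eqref{page}.

A closed flat Lorentzian surface is complete \cite{Car}, so the components of $\Sigma$ are covered by the Minkowski plane. The meridians issuing from one of them then define a local isometry $\bP\to M$. Since $\bP$ is complete and simply connected, this map is the universal covering \cite[Cor.~7.29]{ON}. This is case (3).

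The three cases are mutually exclusive, and the statements on completeness were checked in Examples \ref{exE} and \ref{exP}. This proves Theorem \ref{main}. \qed

\medskip
Both corollaries follow at once. For the last sentence of the first one, note that a vacuum pp-wave is of type N or O. Its curvature is parallel along $V^\perp$ on the dense open set where it is non-zero or locally zero, and hence everywhere.

\end{document}
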